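\documentclass[reqno,10pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ej}[teo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\DeclareMathOperator{\osc}{osc}

\title{A short proof of the norm convergence of nilpotent ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive Walsh's norm convergence theorem from an elementary inequality of van der Corput type and the classical PET induction. The same argument shows that the averages have finite norm-variation.
\end{abstract}

\maketitle

\section{Introduction}

We give a short, self-contained proof of the following theorem of Walsh \cite{W}.

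\begin{teo}\label{main}
Suppose $T_1,\ldots,T_l$ belong to a nilpotent group $G$ of measure preserving transformations of a probability space $(X,\mathcal{X},\mu)$. For any integer valued polynomials $p_{i,j}$ and any $f_1,\ldots,f_d\in L^\infty(X)$, the sequence
\begin{equation}\label{averages}
A_N=\frac1N\sum_{n=1}^N\prod_{j=1}^d\left(T_1^{p_{1,j}(n)}\cdots T_l^{p_{l,j}(n)}\right)f_j
\end{equation}
has a limit in $L^2(X)$.
\end{teo}

The proof uses only the Cauchy--Schwarz inequality and basic facts about commutators. It also bounds the number of $\varepsilon$-jumps of $(A_N)$ by a polynomial in $1/\varepsilon$ (Theorem \ref{variation}).

\subsection{Historical background}

Averages of this kind go back to Furstenberg \cite{F}. For powers of one transformation, convergence is due to Host and Kra \cite{HK} and Ziegler \cite{Z} in the linear case, and to Host and Kra \cite{HK2} and Leibman \cite{L3} in the polynomial case. For commuting transformations with linear iterates it is due to Conze and Lesigne \cite{CL} when $d=2$, and to Tao \cite{T} in general. Theorem \ref{main} was a conjecture of Bergelson and Leibman \cite{BL}.

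\medskip
Walsh's proof has an analytic half and an algebraic half. The first transfers uniform metastability bounds from one family of averages to another, using a Hahn--Banach decomposition, an inverse theorem and an iterated pigeonhole argument. The second shows that the resulting reduction process terminates, by a nested induction resting on Leibman's theory of polynomial mappings \cite{L2}.

\medskip
The later proofs known to us keep Walsh's reduction process. Zorin-Kranich \cite{ZK} streamlined both halves and extended them to amenable groups. Tao \cite{T2} recast the analytic half in nonstandard analysis. Austin \cite{A} recast it in terms of couplings, quoting the algebraic half and an extension theorem for group actions. Recently Liu \cite[Lemma 3.1]{Liu}, following Tao, condensed the analytic half into a Cauchy criterion for doubly indexed operator averages, proved by compactness and an energy decrement.

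\medskip
Here the analytic half becomes a single inequality, proved by expanding a square. No function is split into structured and random parts, and there is no metastability, compactness, ultraproduct or extension of $X$. The algebraic half becomes the ordinary PET induction.

\subsection{Overview of the proof}

To show that the averages of a scalar sequence $a$ converge, take $J$ differences of such averages at widely separated scales and let $\osc(a)$ be the mean of their absolute values. It is enough to show that $\osc(a)$ is small when $J$ is large. In \S\ref{vdc} we prove that, for $u(n)$ and $v$ in the unit ball of a Hilbert space,
$$
\osc\big(\langle u(\cdot),v\rangle\big)^2\le 2\sup_m\,\osc\big(\langle u(\cdot),u(\cdot+m)\rangle\big)+\frac3J .
$$
The usual van der Corput lemma serves to show that averages tend to zero, and so gives nothing when repeated differencing ends at a nonzero constant. The inequality above performs the same differencing, but every constant has zero oscillation.

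\medskip
In \S\ref{convergence} we iterate the inequality on correlations $\int\prod_g g(n)f_g\,d\mu$. This controls norms too, because $\|A_{N'}-A_N\|_2^2$ is a signed average of a correlation in two variables. In \S\ref{polynomial} we check that polynomial correlations become constant after boundedly many steps. Two refinements appear in \S\ref{further}, and the appendix contains examples.

\medskip
Several ingredients come from earlier work. Translating a long average by the variable of a short one is the key step of \cite[Lemma 3.4]{W}, and asking for uniformity in the shift $m$ is also Walsh's idea. The closest statement to our inequality that we know is Liu's qualitative criterion, which passes from operators $P_n$ to $P_nP_{n+m}^*$. Beating the trivial bound in the number of scales is the theme of work on multilinear Hilbert transforms by Tao \cite{T3} and Zorin-Kranich \cite{ZK2}. In that setting Durcik, Kova\v{c} and Thiele \cite{DKT} combined Cauchy--Schwarz with Gaussian telescoping identities to obtain a power saving of the same shape as ours. PET induction is due to Bergelson \cite{B}, and its nilpotent form to Leibman \cite{L1}. Lemma \ref{chain} is a version of results in \cite{L2}, and doubling the variable is a standard device. Our contribution is Proposition \ref{inequality}, together with the observation that it lets these classical tools prove Theorem \ref{main}.

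\section{Oscillation through the Cauchy--Schwarz inequality}\label{vdc}

Let $\Gamma=\Z^q$; Theorem \ref{main} needs only $q=2$. For a finitely supported $\nu:\Gamma\to\R$ and a scalar or vector valued function $u$ on $\Gamma$, write
$$
\nu(u):=\sum_{n}\nu(n)u(n),\qquad \|\nu\|_1:=\sum_n|\nu(n)|,\qquad (\tau_n\nu)(m):=\nu(m-n).
$$

\begin{defi}\label{separated}
A sequence $\nu_1,\ldots,\nu_J$ of finitely supported real functions on $\Gamma$ is \emph{separated} if $\sum_n\nu_j(n)=0$ and $\|\nu_j\|_1\le1$ for all $j$, and
\begin{equation}\label{invariance}
\|\tau_n\nu_j-\nu_j\|_1\le 2^{i-j}\qquad\text{whenever } i<j \text{ and } \nu_i(n)\ne0 .
\end{equation}
The \emph{oscillation} of $a:\Gamma\to\R$ along this sequence is
$$
\osc(a):=\frac1J\sum_{j=1}^J|\nu_j(a)| .
$$
\end{defi}

\begin{prop}\label{inequality}
Fix a separated sequence $\nu_1,\ldots,\nu_J$. Let $v$ and $u(n)$, $n\in\Gamma$, lie in the unit ball of a real Hilbert space, and put $a(n):=\langle u(n),v\rangle$ and $a_m(n):=\langle u(n),u(n+m)\rangle$. Then
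$$
\osc(a)^2\le 2\sup_{m\in\Gamma}\osc(a_m)+\frac3J .
$$
\end{prop}

\begin{proof}
Let $x_j:=\nu_j(u)$, so that $\|x_j\|\le1$ and $\nu_j(a)=\langle x_j,v\rangle$. For suitable signs we have $J\osc(a)=\langle\sum_j\pm x_j,v\rangle$. By Cauchy--Schwarz,
\begin{equation}\label{square}
J^2\osc(a)^2\le\Big\|\sum_{j=1}^J\pm x_j\Big\|^2\le J+2\sum_{j=1}^J\sum_{i<j}|\langle x_i,x_j\rangle| .
\end{equation}
Let $i<j$ and $\nu_i(n)\neq0$. By \eqref{invariance}, the vector $x_j$ is within $2^{i-j}$ of
$$
(\tau_n\nu_j)(u)=\sum_m\nu_j(m)u(n+m).
$$
Taking inner products with $\nu_i(n)u(n)$ and summing over $n$ gives
$$
\Big|\langle x_i,x_j\rangle-\sum_m\nu_j(m)\,\nu_i(a_m)\Big|\le2^{i-j}.
$$
Hence, for each $j$,
$$
\sum_{i<j}|\langle x_i,x_j\rangle|\le 1+\sum_m|\nu_j(m)|\sum_{i<j}|\nu_i(a_m)|\le 1+J\sup_m\osc(a_m).
$$
Insert this in \eqref{square} and divide by $J^2$.
\end{proof}

\section{Norm convergence for systems of finite depth}\label{convergence}

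By multilinearity we may assume that the functions in Theorem \ref{main} are real valued and bounded by $1$. We regard $G$ as a group of operators on real $L^\infty(X)$. These operators preserve products, integrals and the $L^\infty$ norm.

\medskip
The maps $\Gamma\to G$ form a group $G^\Gamma$ under pointwise multiplication, with identity $1$. The shifts $(\sigma_mg)(n):=g(n+m)$ are automorphisms of this group. A \emph{system} is a finite set $\g\subset G^\Gamma$, and a \emph{correlation} of $\g$ is a function
\begin{equation}\label{correlation}
a(n)=\int_X\prod_{g\in\g}g(n)f_g\,d\mu,\qquad \|f_g\|_\infty\le1 .
\end{equation}
Letting a map $g$ occur more than once in the product gives nothing new, since $g(n)f\cdot g(n)f'=g(n)(ff')$. For $h\in\g$ and $m\in\Gamma$, put
$$
\g_h:=\{h^{-1}g:\ g\in\g,\ g\ne h\},\qquad \g_{h,m}:=\g_h\cup\sigma_m\g_h .
$$
We call $\g_{h,m}$ a \emph{reduction} of $\g$. This is the differencing step of PET induction, and it differs from the reduction used in \cite{W}.

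\begin{defi}[Depth of a system]
Let $s\ge0$ be an integer. A system $\g$ has \emph{depth at most $s$} if $|\g|\le1$, or if $s\ge1$ and there is an $h\in\g$ such that $\g_{h,m}$ has depth at most $s-1$ for every $m\in\Gamma$.
\end{defi}

Given $g_1,\ldots,g_d:\Z\to G$, their \emph{double} is the system on $\Z^2$ formed by the maps $(n,n')\mapsto g_j(n)$ and $(n,n')\mapsto g_j(n')$, for $1\le j\le d$.

\begin{teo}\label{quantitative}
Suppose that the double of $g_1,\ldots,g_d$ has depth at most $s$. Let $f_1,\ldots,f_d\in L^\infty(X)$ be real valued and bounded by $1$, and set
$$
b(n):=g_1(n)f_1\cdots g_d(n)f_d,\qquad A_N:=\frac1N\sum_{n=1}^Nb(n).
$$
If the positive integers $N_j\le N_j'$, $1\le j\le J$, satisfy $N_{j+1}\ge8N_j'$ for $j<J$, then
\begin{equation}\label{saving}
\frac1J\sum_{j=1}^J\|A_{N_j'}-A_{N_j}\|_2^2\le12\,J^{-2^{-s}} .
\end{equation}
In particular, $(A_N)$ converges in $L^2(X)$.
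\end{teo}

We first prove the corresponding bound for scalar sequences.

\begin{prop}\label{scalar}
If $a$ is a correlation of a system of depth at most $s$, then $\osc(a)\le3J^{-2^{-s}}$ along every separated sequence of length $J$.
\end{prop}

\begin{proof}
We induct on $s$, with $a$ as in \eqref{correlation}. If $|\g|\le1$, then $a$ is constant and $\osc(a)=0$. Otherwise $s\ge1$, and we take $h$ from the definition of depth. Applying $h(n)^{-1}$ to the integrand gives
$$
a(n)=\langle u(n),f_h\rangle,\qquad u(n):=\prod_{k\in\g_h}k(n)f_{hk}.
$$
For every $m$, the function
$$
a_m(n)=\langle u(n),u(n+m)\rangle=\int_X\prod_{k\in\g_h}k(n)f_{hk}\prod_{k\in\g_h}(\sigma_mk)(n)f_{hk}\,d\mu
$$
is a correlation of $\g_{h,m}$. Proposition \ref{inequality} and the induction hypothesis now give
\[
\osc(a)^2\le6J^{-2^{1-s}}+3J^{-1}\le9J^{-2^{1-s}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{quantitative}]
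The function $a(n,n'):=\langle b(n),b(n')\rangle$ is a correlation of the double. Writing $[N]=\{1,\ldots,N\}$, let
\begin{equation}\label{kernels}
\delta_j:=\frac{\mathbf{1}_{[N_j']}}{N_j'}-\frac{\mathbf{1}_{[N_j]}}{N_j},\qquad \nu_j(n,n'):=\frac14\,\delta_j(n)\delta_j(n').
\end{equation}
Then $\nu_j$ has sum zero, $\|\nu_j\|_1\le1$, and
$$
\nu_j(a)=\tfrac14\|\delta_j(b)\|_2^2=\tfrac14\|A_{N_j'}-A_{N_j}\|_2^2 .
$$
We have $\|\delta_j\|_1\le2$ and $\|\tau_n\delta_j-\delta_j\|_1\le4|n|/N_j$. The support of $\nu_i$ lies in $[N_i']^2$, so for $(n,n')$ in this support and $j>i$,
$$
\|\tau_{(n,n')}\nu_j-\nu_j\|_1\le\frac{2(n+n')}{N_j}\le\frac{4N_i'}{N_j}\le4\cdot8^{i-j}\le2^{i-j}.
$$
Thus $\nu_1,\ldots,\nu_J$ is separated, and Proposition \ref{scalar} yields \eqref{saving}.

\medskip
If $(A_N)$ were not Cauchy, there would be an $\varepsilon>0$ and an infinite sequence of pairs $N_j\le N_j'$ with $N_{j+1}\ge8N_j'$ and $\|A_{N_j'}-A_{N_j}\|_2\ge\varepsilon$. This contradicts \eqref{saving} for large $J$.
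\end{proof}

\section{The depth of polynomial systems}\label{polynomial}

Nilpotency enters only in this section. Write $[x,y]=x^{-1}y^{-1}xy$, and let $G=G_1\supseteq G_2\supseteq\cdots$ be the lower central series. Thus $[G_i,G_j]\subseteq G_{i+j}$, and $G_{c+1}$ is trivial for some $c\ge1$.

\medskip
For $T\in G$ and a polynomial $p:\Gamma\to\Z$, let $T^p\in G^\Gamma$ be the map $n\mapsto T^{p(n)}$. Degrees are total degrees, and the zero polynomial has degree $-\infty$. Fix an integer $D\ge1$, put $r:=cD$, and let $P$ be the group generated by all $T^p$ with $\deg p<D$. The next lemma provides a notion of leading term in $P$ that is unchanged by shifts.

\begin{lema}[cf. \cite{L2}]\label{chain}
There are normal subgroups $P=P_1\supseteq P_2\supseteq\cdots\supseteq P_{r+1}=\{1\}$ of $P$ such that
\begin{equation}\label{shift}
\sigma_mg\in gP_{t+1}\qquad\text{for all } 1\le t\le r,\ g\in P_t,\ m\in\Gamma .
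\end{equation}
\end{lema}

\begin{proof}
Define sets $W_1,W_2,\ldots\subseteq P$ recursively. The set $W_t$ consists of the maps $T^p$ with $\deg p\le D-t$ and the commutators $[x,y]$ with $x\in W_i$, $y\in W_j$ and $i+j=t$. Let $P_t$ be the group generated by $\bigcup_{i\ge t}W_i$, so that $P_1=P$. By induction on $t$, the members of $W_t$ take values in $G_{\lceil t/D\rceil}$. Hence $P_{r+1}=\{1\}$.

\medskip
The set $W_1$ is closed under inverses and generates $P$. For $x\in W_i$ and $y\in W_1$ we have $y^{-1}xy=x[x,y]\in P_i$, so every $P_t$ is normal. The generators of $P_i$ commute with those of $P_j$ modulo $P_{i+j}$, and therefore
\begin{equation}\label{filtration}
[P_i,P_j]\subseteq P_{i+j}.
\end{equation}

Since $\sigma_m$ is a homomorphism and $P_{t+1}$ is normal, it suffices to prove \eqref{shift} for $g\in W_t$. We induct on $t$. If $g=T^p$, then $g^{-1}\sigma_mg=T^{p(\cdot+m)-p}\in W_{t+1}$. Suppose instead that $g=[x,y]$ with $x\in W_i$, $y\in W_j$ and $i+j=t$. By induction, $\sigma_mg=[xx',yy']$ for some $x'\in P_{i+1}$ and $y'\in P_{j+1}$. We use the identities
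$$
[xx',yy']=(x')^{-1}[x,yy']\,x'\,[x',yy'],\qquad [x,yy']=[x,y']\,(y')^{-1}[x,y]\,y'.
$$
By \eqref{filtration}, in $P/P_{t+1}$ the elements $[x',yy']$ and $[x,y']$ are trivial, while $[x,yy']$ and $[x,y]$ are central. So $[xx',yy']\equiv[x,yy']\equiv[x,y]$ modulo $P_{t+1}$.
\end{proof}

\begin{teo}\label{pet}
Every system $\g\subseteq P$ with at most $K$ elements has depth bounded in terms of $r$ and $K$ alone.
\end{teo}

\begin{proof}
Every reduction of $\g$ lies in $P\setminus\{1\}$ and has at most $2K$ elements. It therefore suffices to treat systems that do not contain $1$.

\medskip
If $g\in P_t\setminus P_{t+1}$, say that $g$ has \emph{level} $t$ and \emph{leading term} $gP_{t+1}$. The \emph{weight} of $\g$ is $w(\g)=(w_1,\ldots,w_r)$, where $w_t$ counts the distinct leading terms of its elements of level $t$. We order $\Z_{\ge0}^r$ lexicographically, comparing $w_1$ first. This is a well-ordering.

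\medskip
Suppose $\g$ is nonempty, and choose $h\in\g$ whose level $t$ is as large as possible. If $g\in\g$ has level $i<t$, then $h\in P_{i+1}$, so $h^{-1}g$ has the same level and leading term as $g$. The other elements of $\g$ have level $t$. Multiplication by $h^{-1}$ keeps them in $P_t$, and it permutes $P_t/P_{t+1}$, sending the leading term of $h$ to the trivial coset. Hence
$$
w_i(\g_h)=w_i(\g)\quad(i<t),\qquad w_t(\g_h)=w_t(\g)-1 .
$$
Shifts preserve levels and leading terms by \eqref{shift}, so
\begin{equation}\label{descent}
w(\g_{h,m})=w(\g_h)<w(\g)\qquad\text{for every } m\in\Gamma .
\end{equation}

Define $s(w,K)$ for all $K$ by recursion on $w$, setting $s(0,K):=0$ and, for $w\ne0$,
$$
s(w,K):=1+\max\big\{s(w',2K):\ w'<w,\ w'\in\{0,\ldots,2K\}^r\big\}.
$$
The maximum is over a finite set, so $s(w,K)$ is finite. The weight of $\g_{h,m}$ lies in $\{0,\ldots,2K\}^r$. By \eqref{descent} and induction on the weight, $\g$ has depth at most $s(w(\g),K)$. Finally, $w(\g)$ lies in the finite set $\{0,\ldots,K\}^r$, which gives a bound depending only on $r$ and $K$.
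\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Gamma=\Z^2$, and let $D$ exceed the degrees of all the $p_{i,j}$. The double of the maps $g_j=T_1^{p_{1,j}}\cdots T_l^{p_{l,j}}$ is a subset of $P$ with at most $2d$ elements. It has finite depth by Theorem \ref{pet}, so Theorem \ref{quantitative} applies.
\end{proof}

\section{Further results}\label{further}

The version for several variables, \cite[Theorem 5.1]{W}, has the same proof.

\begin{teo}\label{folner}
Theorem \ref{main} remains true for polynomials $p_{i,j}:\Z^k\to\Z$ and averages over any F{\o}lner sequence $(\Phi_N)$ in $\Z^k$. The limit does not depend on the F{\o}lner sequence.
\end{teo}

\begin{proof}
If convergence fails, there is an $\varepsilon>0$ such that $\|A_{N'}-A_N\|_2\ge\varepsilon$ for pairs $N\le N'$ with $N$ arbitrarily large. Choose such pairs $N_j\le N_j'$ one at a time, and define $\nu_j$ on $\Z^{2k}$ as in \eqref{kernels}, with $\mathbf{1}_{\Phi_N}/|\Phi_N|$ in place of $\mathbf{1}_{[N]}/N$. At stage $j$, condition \eqref{invariance} involves only finitely many translations. By the F{\o}lner property it holds once $N_j$ is large enough. Proposition \ref{scalar} and Theorem \ref{pet}, with $\Gamma=\Z^{2k}$, then give $\varepsilon^2\le12J^{-2^{-s}}$ for a fixed $s$ and all $J$, a contradiction. Interlacing two F{\o}lner sequences shows that they give the same limit.
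\end{proof}

Avigad and Rute \cite{AR} asked for uniform bounds on the fluctuations of multiple ergodic averages. For commuting transformations with linear iterates, norm-variation estimates are given in \cite{DKST} for two transformations and in \cite{DDRST} for any number, under weaker integrability assumptions than ours. We have not found the following general statement in the literature.

\begin{teo}\label{variation}
Let $A_N$ be as in \eqref{averages}, with $\|f_j\|_\infty\le1$. There are finite constants $C$ and $\rho$, depending only on $d$, the nilpotency class of $G$ and the largest degree of the $p_{i,j}$, such that
$$
\sum_{j\ge1}\|A_{N_{j+1}}-A_{N_j}\|_2^\rho\le C\qquad\text{for all } N_1<N_2<\cdots .
$$
\end{teo}

\begin{proof}
We may assume that the $f_j$ are real valued. Let $s$ be the bound from Theorem \ref{pet} for the depth of the double. For $0<\varepsilon\le2$, call $j$ an $\varepsilon$-jump if $\|A_{N_{j+1}}-A_{N_j}\|_2\ge\varepsilon$. Since $\|A_{N'}-A_N\|_2\le2(1-N/N')$ for $N\le N'$, every $\varepsilon$-jump satisfies $N_{j+1}\ge e^{\varepsilon/2}N_j$.

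\medskip
Put $L:=\lceil6/\varepsilon\rceil$. Keep the first $\varepsilon$-jump, discard the next $L$, keep the next one, and so on. As $e^{L\varepsilon/2}>8$, the pairs $(N_j,N_{j+1})$ that we keep satisfy the hypothesis of Theorem \ref{quantitative}. By \eqref{saving} there are at most $(12/\varepsilon^2)^{2^s}$ of them. Since $L+1\le10/\varepsilon$, the total number of $\varepsilon$-jumps is at most
$$
\frac{10}{\varepsilon}\left(\frac{12}{\varepsilon^2}\right)^{2^s}.
$$
Summing over dyadic values of $\varepsilon$ proves the theorem with $\rho=2^{s+1}+2$.
\end{proof}

\appendix
\section{Two examples of reductions}

\begin{ej}
Let $T$ and $S$ commute, and put $R=T^{-1}S$. Taking $h$ to be the first listed element each time, and reducing with shifts $m,m',m''$, we get
\begin{align*}
\{T^{n^2},S^{n^2}\}&\longrightarrow\{R^{n^2},R^{(n+m)^2}\}\\
&\longrightarrow\{R^{2mn+m^2},R^{2m(n+m')+m^2}\}\longrightarrow\{R^{2mm'}\}.
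\end{align*}
The process stops earlier if two listed elements coincide. So the initial system has depth at most $3$.
\end{ej}

\begin{ej}
For Tao's theorem \cite{T} one can dispense with \S\ref{polynomial}. Let $G$ be abelian, let $U_1,\ldots,U_K:\Gamma\to G$ be homomorphisms, and let $a(n)=\int\prod_{i=1}^KU_i(n)f_i\,d\mu$ with $\|f_i\|_\infty\le1$. Put $V_i=U_1^{-1}U_i$ and $u(n)=\prod_{i=2}^KV_i(n)f_i$. Then $a(n)=\langle u(n),f_1\rangle$, and
$$
a_m(n)=\int_X\prod_{i=2}^KV_i(n)\big(f_i\cdot V_i(m)f_i\big)\,d\mu
$$
has the same form as $a$ with one factor fewer. After $K-1$ applications of Proposition \ref{inequality} we reach constants, so $\osc(a)\le3J^{-2^{1-K}}$. Taking $K=2d$ shows that the averages $\frac1N\sum_{n=1}^NT_1^nf_1\cdots T_d^nf_d$ satisfy \eqref{saving} with $s=2d-1$.
\end{ej}

\end{document}
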